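\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Gm}{\widehat{\mathbb{G}}_m}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frakc}{\mathfrak{c}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\fraks}{\mathfrak{s}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
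\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\one}{\mathbf{1}}

\usepackage{hyperref}
\begin{document}

\title{The Andr\'e--Oort conjecture modulo $p$ for Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a mod $p$ Andr\'e--Oort theorem, in the sense of Edixhoven and Richard, for the ordinary locus of any power of a Hilbert modular variety at a totally split prime. It applies to all CM points which do not involve a power of an elliptic curve, and it does not assume the Riemann hypothesis. We deduce it from a rigidity theorem: a subvariety which is stable under a non-scalar product of partial Frobenii is special. We also obtain equidistribution and mixing theorems for packets of ordinary points, and a non-vanishing theorem for toric periods mod $p$ as the CM field varies.
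\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a totally real field of degree $d>1$, let $\frakc$ be a fractional ideal of $F$, and let $N\geq 3$. Let $p$ be a prime which is unramified in $F$ and prime to $N\frakc$. The Hilbert modular variety $M$ over $\bbZ_{(p)}$ parametrizes abelian schemes $A$ of dimension $d$ with an action of $O_F$, a $\frakc$-polarization $\lambda$, and a level structure $\eta:(O_F/N)^2\simeq A[N]$. It is smooth of relative dimension $d$, see \cite{Rap78}. For every $n$, the Zariski closure of a set of CM points of $M^n_{\bar\bbQ}$ is a finite union of special subvarieties. This is a case of the Andr\'e--Oort conjecture, which is now a theorem \cite{Tsi18}.

Fix an embedding $\bar\bbQ\subset\bar\bbQ_p$, let $k=\bar\bbF_p$ be the residue field, and let $Y\subset M_k$ be the ordinary locus. A CM point $z\in M^n(\bar\bbQ)$ has a reduction $\red(z)\in M^n(k)$. Every point of $Y^n(k)$ arises in this way, so the closure of a set of such reductions can be any closed subset of $Y^n$. Edixhoven and Richard \cite{ER20} proposed to reduce entire Galois orbits instead, and to ask whether the closure is then a finite union of special subvarieties. The special subvarieties of $Y^n$ that we need are those cut out by endomorphisms, see Definition \ref{def:special}. They are irreducible components of reductions of special subvarieties of $M^n_{\bar\bbQ}$.

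Call a CM point $z=(z_1,\dots,z_n)$ \emph{admissible} if it has ordinary reduction, and if none of the abelian varieties $A_{z_j}$ is isogenous to a power of an elliptic curve. When $d$ is prime, the second condition says that each $A_{z_j}$ is simple. When $p$ splits completely in $F$, the first says that $p$ splits completely in the CM fields, so that admissibility is preserved by $\Gal(\bar\bbQ/\bbQ)$. Our main result answers the question for these points.

\begin{theorem}\label{thm:main}
Suppose that $p$ splits completely in $F$, and let $n\geq1$.
\begin{enumerate}
\item Let $\Sigma\subset M^n(\bar\bbQ)$ be a $\Gal(\bar\bbQ/\bbQ)$-stable set of admissible CM points. Then the Zariski closure of $\red(\Sigma)$ in $Y^n$ is a finite union of special subvarieties.
\item Let $V\subset Y^n$ be closed, and let $\epsilon>0$. There is a finite union $V'\subset V$ of special subvarieties such that, for every admissible $z$, the proportion of Galois conjugates of $z$ which reduce into $V\setminus V'$ is at most $\epsilon$.
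\end{enumerate}
\end{theorem}

The analogue of (1) for a product of two modular curves was proved in \cite{ER20} under the generalized Riemann hypothesis, which supplies small primes that split in the CM fields. Other results in characteristic $p$ concern subvarieties which carry more structure from the start. Hida \cite{Hid10}, using the rigidity theorem of Chai \cite{Cha08}, treats subvarieties of powers of $M_k$ which are stable under the Hecke action of the torus of one fixed CM field. Chai \cite{Cha03} and Jiang \cite{Jia23} study subvarieties which are linear in Serre--Tate coordinates, and Jiang also studies closures of families of special subvarieties of positive dimension. In Theorem \ref{thm:main} the CM fields vary, and nothing is assumed about them at any prime other than $p$. To our knowledge the theorem is new for every $F$, already for $n=1$.

We can weaken the assumptions if we replace Galois orbits by \emph{packets}. The packet $P(x)$ of $x\in Y^n(k)$ is its orbit under the class group of the norm one torus of its CM algebra, see \S\ref{subsec:packets}. It is a finite set. For $x,y\in Y(k)$, let $\delta(x,y)\leq\infty$ be the least degree of an $O_F$-linear isogeny $A_x\to A_y$.

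\begin{theorem}\label{thm:packets}
Suppose that $F$ has at least two primes above $p$.
\begin{enumerate}
\item The Zariski closure of any union of packets in $Y^n$ is a finite union of special subvarieties.
\item Suppose that $p$ splits completely in $F$. Let $x^{(m)}\in Y^n(k)$ be a sequence such that each coordinate $x^{(m)}_j$ eventually leaves every finite set, and $\delta(x_j^{(m)},x_{j'}^{(m)})\to\infty$ for $j\neq j'$. Then for every nowhere dense closed $V\subset Y^n$,
\[\lim_{m\to\infty}\frac{|P(x^{(m)})\cap V|}{|P(x^{(m)})|}=0.\]
\end{enumerate}
\end{theorem}

For $n=1$, part (2) is a mod $p$ counterpart of Duke's equidistribution theorem, and for $n=2$ it contains a counterpart of the mixing conjecture of Michel and Venkatesh; see \cite{MV06} and \cite{Kha19}. It has the following consequence. A packet $P\subset Y(k)$ is a torsor under a finite abelian group $C_P$. For a regular function $f$ on $Y$, let $\nu(f,P)$ be the dimension of the span of the $C_P$-translates of $f|_P$. If $p\nmid|P|$ and $x\in P$, this is the number of characters $\chi:C_P\to k^\times$ for which the toric period $\sum_{t}\chi(t)f(t\cdot x)$ is non-zero.

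\begin{corollary}\label{cor:periods}
Suppose that $p$ splits completely in $F$, and that $f$ is non-constant on every connected component of $Y$. For every $s$, only finitely many packets $P$ satisfy $\nu(f,P)<s$.
\end{corollary}

In characteristic zero, Burungale and Hida \cite{BH16} deduced a result of this type from the Andr\'e--Oort conjecture.

All of these statements come from a theorem on the dynamics of partial Frobenii. Let $I$ be the set of primes of $F$ above $p$. In \S\ref{subsec:frob} we recall commuting endomorphisms $\Phi_\frakp$ of $Y$, for $\frakp\in I$, whose product is a power of Frobenius. To an integer matrix $\alpha=(\alpha_{j,\frakp})\in\bbZ^{n\times I}$ we attach the homeomorphism $\Phi^\alpha$ of $Y^n$ which acts on the $j$-th factor by $\prod_\frakp\Phi_\frakp^{\alpha_{j,\frakp}}$.

\begin{theorem}\label{thm:rigid}
Suppose that no row of $\alpha$ is constant. Then every irreducible closed subvariety $Z\subset Y^n$ with $\Phi^\alpha(Z)=Z$ is special.
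\end{theorem}

Some condition on $\alpha$ is needed, since every subvariety is stable under a power of Frobenius. This fact is also what drives the proof, for it means that $Z$ is stable under a group of rank two. A subgroup of finite index fixes any given smooth point of $Z$, and acts on the Serre--Tate torus there through elements of the CM fields. The different rates of contraction force the germ of $Z$ to be a product. On each factor, some element of the group acts by $p$-adic units. These units have infinite order, because the same algebraic numbers have non-zero valuation at another prime above $p$. Chai's rigidity argument then shows that the germ is a subtorus, and the isogeny theorems of Zarhin and de Jong produce enough endomorphisms to cut out $Z$. To deduce Theorem \ref{thm:main}, we show that the reduction of an admissible Galois orbit is a union of $\Phi^\alpha$-orbits, with $\alpha$ in a fixed finite set of such matrices.

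We do not prove the mod $p$ conjecture in full. We treat only ordinary points, and the method gives nothing when $p$ is inert in $F$, or for Galois orbits of powers of elliptic curves. In the last two cases the only symmetry available at $p$ is Frobenius itself. In particular we do not recover the theorem of \cite{ER20}.

\section{Partial Frobenii}
In this section we define the partial Frobenii, and compute their action on closed points and on formal neighborhoods. We write $O_p=O_F\otimes\bbZ_p$ and $F_p=F\otimes\bbQ_p$, and we let $v_\frakp$ be the normalized valuation of $F_\frakp$.

\subsection{Ordinary points}
For $x\in Y(k)$, the $p$-divisible group of $A_x$ splits canonically as
\[A_x[p^\infty]=(T^0_x\otimes\mu_{p^\infty})\times(T_x^\et\otimes\bbQ_p/\bbZ_p),\]
where $T_x^0$ and $T_x^\et$ are free $O_p$-modules of rank one. A homomorphism $f:A_x\to A_y$ induces maps $f^0$ and $f^\et$ on these modules.

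Let $K_x=\End_{O_F}(A_x)\otimes\bbQ$. By Tate's theorem $K_x\neq F$, and the map $f\mapsto(f^0,f^\et)$ embeds $K_x\otimes\bbQ_p$ in $F_p\times F_p$. Hence this map is an isomorphism. The Rosati involution $f\mapsto\bar f$ is positive and exchanges the two factors. It follows that $K_x$ is a CM quadratic extension of $F$ in which every $\frakp\in I$ splits. In particular, $f\mapsto f^0_\frakp$ is an embedding of fields $K_x\to F_\frakp$.

\subsection{Serre--Tate coordinates}
Let $x=(x_1,\dots,x_n)\in Y^n(k)$. We put $A_x=\prod_jA_{x_j}$, and define $T^0_x$ and $T^\et_x$ as direct sums. We write the group law of formal tori additively.

\begin{theorem}[{Serre--Tate, see \cite[Theorem 2.1]{Kat81}}]\label{thm:ST}
The deformation space of an ordinary abelian variety over $k$ is the formal torus $\Hom_{\bbZ_p}(T^\et,T^0)\otimes\Gm$ over $W(k)$. A homomorphism $f$ lifts to the deformations with parameters $z$ and $z'$ if and only if $f^0z=z'f^\et$.
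\end{theorem}

The polarizations lift to every $O_F$-linear deformation, since $T^\et_{x_j}$ has rank one over $O_p$. The completion of $Y^n$ at $x$ is therefore the formal torus $\calT_x=\Lambda_x\otimes\Gm$ over $k$, where
\[\Lambda_x=\bigoplus_{j}\Hom_{O_p}(T^\et_{x_j},T^0_{x_j})=\bigoplus_{j,\frakp}\Lambda_{j,\frakp}.\]
Each $\Lambda_{j,\frakp}$ is free of rank one over $O_{F_\frakp}$.

\subsection{Special subvarieties}
Let $A=A_1\times\dots\times A_n$ be the universal abelian scheme over $Y^n$. Let $H_m\to Y^n$ be the scheme of $m$-tuples of endomorphisms of $A$, which are not required to commute with $O_F$. It is a disjoint union of schemes which are finite and unramified over $Y^n$.

\begin{definition}\label{def:special}
A \emph{special subvariety} of $Y^n$ is the image of an irreducible component of $H_m$, for some $m\geq0$.
\end{definition}

\begin{remark}
The same scheme can be defined over $M^n_{W(k)}$. By Theorem \ref{thm:ST}, its completion at an ordinary point is the kernel of a homomorphism of formal tori, and so is flat over $W(k)$. Thus a special subvariety of $Y^n$ is an irreducible component of the ordinary locus in the reduction of a special subvariety of PEL type.
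\end{remark}

\subsection{Definition of the partial Frobenii}\label{subsec:frob}
Choose $h\geq1$ such that $p^h\equiv1\pmod N$, and such that each $\frakp^h$ has a generator $\rho_\frakp\equiv1\pmod N$. After multiplying one generator by a unit, we have $\prod_\frakp\rho_\frakp=p^h$. Put $q=p^{2h}$.

Let $(A,\lambda,\eta)$ be an ordinary point of $M$ over an $\bbF_p$-scheme. The connected part $A[\rho_\frakp^2]^0$ is finite flat, $O_F$-stable, and maximal isotropic in $A[\rho_\frakp^2]$. Let $\pi:A\to A'$ be the quotient by it. There is a unique $\frakc$-polarization $\lambda'$ of $A'$ with $\pi^*\lambda'=\rho_\frakp^2\lambda$, and we set
\[\Phi_\frakp(A,\lambda,\eta)=(A',\lambda',\pi\circ\eta).\]
The morphisms $\Phi_\frakp:Y\to Y$ commute and are defined over $\bbF_p$. Their product is the $q$-power Frobenius, because $A[q]^0$ is the kernel of the $q$-power Frobenius isogeny.

Let $\one\in\bbZ^{n\times I}$ be the matrix whose entries are all $1$. If $0\leq\alpha\leq m\one$, then $\Phi^\alpha$ and $\Phi^{m\one-\alpha}$ are commuting endomorphisms of $Y^n$ whose composite is a power of Frobenius. Hence they are homeomorphisms, and we obtain an action $\alpha\mapsto\Phi^\alpha$ of the group $\bbZ^{n\times I}$ on the topological space $Y^n$. The orbit of each closed point is finite.

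\subsection{Action on closed points}
Let $x=(A,\lambda,\eta)\in Y(k)$, and let $t\in K_x\otimes\bbA_f^p$ satisfy $t\bar t=1$. There is a prime-to-$p$ quasi-isogeny $f:A\to A'$ such that $ft$ is an isomorphism of prime-to-$p$ Tate modules. We transport the $O_F$-action and $\lambda$ by $f$, and $\eta$ by $ft$. Since $t$ preserves the Weil pairing, this gives a point $t\cdot x\in Y(k)$. The map $f$ identifies $K_x$ with $K_{t\cdot x}$, compatibly with the embeddings in the fields $F_\frakp$. The same construction applies to CM points over $\bar\bbQ$, and it commutes with reduction.

The next lemma says that partial Frobenii move an ordinary point by elements of its torus. For a description of this kind on Shimura varieties of abelian type, through canonical liftings, see \cite[\S2]{Lee22}.

\begin{lemma}\label{lemma:points}
Let $x\in Y(k)$ and $\alpha\in\bbZ^I$. There exists $t\in K_x$ with $t\bar t=1$ and $v_\frakp(t^0)=h\alpha_\frakp$ for all $\frakp\in I$. For any such $t$, viewed in $K_x\otimes\bbA_f^p$, we have $\Phi^\alpha(x)=t\cdot x$.
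\end{lemma}
\begin{proof}
By approximation there is $s\in K_x^\times$ with $v_\frakp(s^0)=h\alpha_\frakp$ and $v_\frakp(s^\et)=0$ for all $\frakp$, and we can take $t=s/\bar s$.

Now let $t$ be any such element, and assume first that $\alpha\geq0$. Let $\pi:A_x\to A_{\Phi^\alpha(x)}$ be the quotient isogeny, and put $\rho=\prod_\frakp\rho_\frakp^{\alpha_\frakp}$. The quasi-isogeny $\rho^{-1}\pi$ preserves the polarizations, the prime-to-$p$ Tate modules and the level structures. At $\frakp$ it has valuation $h\alpha_\frakp$ on $T^0$ and $-h\alpha_\frakp$ on $T^\et$, and so does $t$. Hence $f=\rho^{-1}\pi t^{-1}$ is a prime-to-$p$ quasi-isogeny, which exhibits $\Phi^\alpha(x)$ as $t\cdot x$.

In general, choose $\beta\geq0$ with $\alpha+\beta\geq0$, and an element $t'$ as above for $\beta$. Then $\Phi^\beta(t\cdot x)=t't\cdot x=\Phi^{\alpha+\beta}(x)$, and $\Phi^\beta$ is injective.
\end{proof}

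\subsection{Action near a fixed point}
The group $(F_p^\times)^n$ acts on $\Lambda_x\otimes\bbQ_p$, with the $(j,\frakp)$-component acting on $\Lambda_{j,\frakp}\otimes\bbQ_p$.

\begin{lemma}\label{lemma:local}
Let $x\in Y^n(k)$, and let $B_x\subset\bbZ^{n\times I}$ be its stabilizer. There is a homomorphism $c:B_x\to(F_p^\times)^n$ with the following properties.
\begin{enumerate}
\item If $\beta\geq0$, then $\Phi^\beta$ acts on $\calT_x$ as multiplication by $c(\beta)$.
\item We have $v_\frakp(c(\beta)_{j,\frakp})=2h\beta_{j,\frakp}$.
\item If the $j$-th row of $\beta$ is non-zero, then none of the $c(\beta)_{j,\frakp}$, for $\frakp\in I$, is a root of unity.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta\in B_x$ with $\beta\geq0$. Composing the quotient isogeny with the isomorphism $\Phi^\beta(x)\simeq x$ gives endomorphisms $\gamma_j\in K_{x_j}$ of the $A_{x_j}$. Their kernels show that $\gamma_j^\et$ is a unit and that $v_\frakp(\gamma_j^0)=2h\beta_{j,\frakp}$. The quotient isogeny exists over all of $\calT_x$, so by Theorem \ref{thm:ST} the map $\Phi^\beta$ acts on the $j$-th factor by
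\[c(\beta)_j=\gamma_j^0/\gamma_j^\et=(\gamma_j/\bar\gamma_j)^0.\]
This is multiplicative in $\beta$. As $B_x$ has finite index, it is generated by its non-negative elements, and $c$ extends to $B_x$. This gives (1) and (2).

For any $\beta\in B_x$, the elements $c(\beta)_{j,\frakp}$ are the images of a single element of $K_{x_j}^\times$ under the embeddings $K_{x_j}\to F_\frakp$. If one of them is a root of unity, then all of them are, and the $j$-th row of $\beta$ vanishes by (2).
\end{proof}

\section{Linearity Criterion}
\subsection{Subschemes of formal tori}
Let $\Lambda$ be a finite free $\bbZ_p$-module, and let $\calT=\Lambda\otimes\Gm$ over $k$. We use the standard coordinates on $\calT$, in which multiplication by $p$ raises each coordinate to the $p$-th power. The ring $\End(\Lambda)$ acts continuously on $\calT$. Throughout this subsection, $\calZ\subset\calT$ is a non-empty closed formal subscheme which is formally smooth.

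An injective endomorphism of $\Lambda$ induces a finite endomorphism of $\calT$. If it maps $\calZ$ to itself, then it acts injectively on the domain $\calO(\calZ)$, for dimension reasons. We will use this several times.

\begin{lemma}\label{lemma:split}
Let $\Lambda=\Lambda'\oplus\Lambda''$, and write $\calT=\calT'\times\calT''$ accordingly. Let $u\in\GL(\Lambda')$, and let $v\in p\,\End(\Lambda'')$ be injective. If $(u,v)$ maps $\calZ$ to itself, then $\calZ=\calZ'\times\calZ''$, where $\calZ'=\calZ\cap\calT'$ and $\calZ''=\calZ\cap\calT''$ are formally smooth.
\end{lemma}
\begin{proof}
The sequence $(u,v)^{r!}$ converges to the projection onto $\calT'$. This projection therefore retracts $\calZ$ onto $\calZ'$. A retract of a formally smooth formal scheme is formally smooth. The map $\calZ\to\calZ'$ is surjective on tangent spaces, so it is formally smooth, and its fiber is $\calZ''$. We can thus choose an isomorphism
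\[\calZ'\times\calZ''\xrightarrow{\sim}\calZ,\qquad(s,y)\mapsto(s,w(s,y)),\]
with $w(0,y)=y$. Let $R=\calO(\calZ'\times\calZ'')$, and let $\fraks\subset R$ be the ideal generated by the maximal ideal $\frakm'$ of $\calO(\calZ')$.

Let $f\in\calO(\calT)$ vanish on $\calZ$. Then $f(u^rs,v^rw(s,y))=0$ for all $r$. The coordinates of $w(s,y)-y$ lie in $\fraks$, so those of $v^r(w(s,y)-y)$ lie in $\fraks^{p^r}$. It follows that
\[f(u^rs,v^ry)\in\fraks^{p^r}.\]
Now $u$ restricts to an automorphism of $\calZ'$, and $v$ acts injectively on $\calO(\calZ'')$. Hence $(u,v)$ acts injectively on $R/\fraks^{p^r}=(\calO(\calZ')/\frakm'^{p^r})\otimes_k\calO(\calZ'')$, and $f(s,y)\in\fraks^{p^r}$. As $r$ is arbitrary, $f$ vanishes on $\calZ'\times\calZ''$. So $\calZ'\times\calZ''\subset\calZ$, and both are formally smooth of the same dimension.
\end{proof}

The following is a form of Chai's rigidity theorem \cite{Cha08}. We need it for a single automorphism, so we include his argument.

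\begin{lemma}\label{lemma:chai}
Suppose that $g\in\GL(\Lambda)$ maps $\calZ$ to itself, and that no eigenvalue of $g$ is a root of unity. Then $\calZ$ is a formal subtorus.
\end{lemma}
\begin{proof}
Replacing $g$ by a power, we may assume that $g\equiv1\pmod{p^2}$. Then $\xi=\log g$ is an injective endomorphism of $\Lambda$, and $g^{p^r}\equiv1+p^r\xi\pmod{p^{2r}}$. Write $\calO(\calZ)=k[[x]]$ with $x=(x_1,\dots,x_e)$, and let $\frakm$ be its maximal ideal. Let $z(x)$ be the tautological point of $\calT$, and let $w_i(x)$ be the coordinates of $\xi z(x)$.

Let $f\in\calO(\calT)$ vanish on $\calZ$. We claim that
\[G(x,y)=f(z(x)+\xi z(y))\in k[[x,y]]\]
is zero. If it is not, let $b$ be the least degree in $y$ of a monomial of $G$, and let $a$ be the least degree in $x$ among the monomials of degree $b$ in $y$. Choose $r$ such that $p^r>\max(a,b+1)$, and such that the coefficients of the $w_i$ in degrees at most $b$ lie in $\bbF_{p^r}$. Since $f(g^{p^r}z(x))=0$, we have
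\[f(z(x)+p^r\xi z(x))\in\frakm^{p^{2r}}.\]
The coordinates of $p^r\xi z(x)$ are the $w_i(x)^{p^r}$, which are congruent to $w_i(x^{p^r})$ modulo $\frakm^{(b+1)p^r}$. Hence $G(x,x^{p^r})\in\frakm^{(b+1)p^r}$. On the other hand, the monomials of $G$ of bidegree $(a,b)$ give distinct monomials of degree $a+bp^r<(b+1)p^r$ in $G(x,x^{p^r})$, and all the other monomials of $G$ give terms of larger degree. This contradiction proves the claim.

Setting $x=0$, we find that $\xi$ maps $\calZ$ to itself. Then $1\times\xi$ acts injectively on $k[[x,y]]$, so $f(z(x)+z(y))=0$. Thus $\calZ$ is closed under addition. By continuity it is stable under $\bbZ_p$, and in particular under $-1$. It is therefore a formally smooth subgroup of $\calT$, that is, a subtorus.
\end{proof}

\subsection{Linearity of invariant subvarieties}
Until the end of this section, $\alpha$ and $Z$ are as in Theorem \ref{thm:rigid}. Let $b_1<\dots<b_s$ be the values of the entries of $\alpha$. For $x\in Y^n(k)$, let $\Lambda^{(i)}\subset\Lambda_x$ be the sum of the $\Lambda_{j,\frakp}$ with $\alpha_{j,\frakp}=b_i$.

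\begin{proposition}\label{prop:linear}
Let $x\in Z(k)$ be a smooth point. The completion $\widehat Z_x$ is a subtorus $L\otimes\Gm$ of $\calT_x$, and $L=\bigoplus_iL_i$ with $L_i\subset\Lambda^{(i)}$.
\end{proposition}
\begin{proof}
Since $Z$ is defined over a finite field, there is $m\geq1$ such that $\Phi^{m\one}$ and $\Phi^{m\alpha}$ both preserve $Z$ and fix $x$. Put $\beta_i=m(\alpha-b_i\one)$. By Lemma \ref{lemma:local}, $c(\beta_i)$ is invertible on $\Lambda^{(i)}$, and is divisible by $p$ on $\Lambda^{(i')}$ for $i'>i$. No row of $\beta_i$ is zero, so no eigenvalue of $c(\beta_i)$ is a root of unity.

Suppose by induction that
\[\widehat Z_x=(L_1\otimes\Gm)\times\dots\times(L_{i-1}\otimes\Gm)\times\calZ,\]
where $\calZ$ is a formally smooth subscheme of $\bigoplus_{i'\geq i}\Lambda^{(i')}\otimes\Gm$. For large $r$ we have $\beta_i+rm\one\geq0$. The corresponding morphism preserves $Z$, so $c(\beta_i)c(m\one)^r$ maps $\calZ$ to itself. The element $c(m\one)$ also maps $\calZ$ to itself, and it acts injectively on $\calO(\calZ)$. Hence $c(\beta_i)$ maps $\calZ$ to itself. Lemma \ref{lemma:split} now splits off the factor of $\calZ$ in $\Lambda^{(i)}\otimes\Gm$, and Lemma \ref{lemma:chai} shows that this factor is a subtorus.
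\end{proof}

\subsection{Proof of the rigidity theorem}
To pass from linearity to endomorphisms, we use the isogeny theorems.

\begin{theorem}\label{thm:tate}
Let $B$ be an abelian variety over a field which is finitely generated over $\bbF_p$.
\begin{enumerate}
\item \textup{(Tate, Zarhin, Mori; see \cite[Chapter XII]{MB85})} For $\ell\neq p$, the Galois representation $V_\ell B$ is semisimple, and its endomorphism algebra is $\End(B)\otimes\bbQ_\ell$.
\item \textup{(de Jong \cite[Theorem 2.6]{dJ98})} We have $\End(B)\otimes\bbZ_p=\End(B[p^\infty])$.
\end{enumerate}
\end{theorem}

\subsubsection{}\label{subsub:classes}
Choose a finite extension of $\bbF_q$ over which $Z$ is defined. Let $U$ be the smooth locus of the resulting model, and let $\calK$ be its function field. Put $D=\End(A_{\bar\calK})$, and let
\[J=\{j:\End_{O_F}(A_{j,\bar\calK})\otimes\bbQ=F\}.\]
Let $\Omega$ be the set of pairs $a=(j,\sigma)$, where $j\in J$ and $\sigma:F\to\bar\bbQ_p$ is an embedding. We write $\alpha_a=\alpha_{j,\frakp}$, where $\frakp$ is the prime induced by $\sigma$. Let $e_a\in D\otimes\bar\bbQ_p$ be the idempotent attached to $a$ by the action of $O_F^n$.

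The Tate module of the \'etale quotient of $A_j[p^\infty]$ gives a character $\pi_1(U)\to O_p^\times$. Let $\psi_a$ be its composite with $\sigma$. We write $a\sim b$ if $\psi_a/\psi_b$ has finite order, and we let $\kappa$ be the number of equivalence classes in $\Omega$.

\begin{lemma}\label{lemma:homs}
If $a\sim b$, there are $f\in e_b(D\otimes\bar\bbQ_p)e_a$ and $f'\in e_a(D\otimes\bar\bbQ_p)e_b$ with $f'f=e_a$.
\end{lemma}
\begin{proof}
We have $\psi_a=\psi_b$ on a connected finite \'etale cover $U'$ of $U$. Fix $\ell\neq p$ and an isomorphism $\bar\bbQ_\ell\simeq\bar\bbQ_p$, and let $V_a=e_a(V_\ell A\otimes\bar\bbQ_\ell)$. Let $y$ be a closed point of $U'$ whose residue field has $Q$ elements. The Frobenius endomorphism $\pi$ of $A_{j,y}$ satisfies $\pi\bar\pi=Q$, and $\sigma(\pi^\et)=\psi_a(\Frob_y)$, where $a=(j,\sigma)$ and $\Frob_y$ is the arithmetic Frobenius. Hence the trace of $\Frob_y$ on $V_a$ is
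\[\sigma(\pi+\bar\pi)=\psi_a(\Frob_y)+Q\,\psi_a(\Frob_y)^{-1}.\]
The same holds for $b$. By the Chebotarev density theorem and semisimplicity, $V_a\simeq V_b$ as representations of $\pi_1(U')$. By Theorem \ref{thm:tate}(1), such an isomorphism and its inverse come from $D\otimes\bar\bbQ_\ell$.
\end{proof}

\begin{lemma}\label{lemma:nonsplit}
Let $x$ and $L$ be as in Proposition \ref{prop:linear}. For $j\in J$ and $\frakp\in I$, the projection $L\to\Lambda_{j,\frakp}$ is non-zero.
\end{lemma}
\begin{proof}
Suppose that it is zero. Then the connected-\'etale sequence of $A_j[\frakp^\infty]$ splits over $\widehat\calO_{Z,x}$, and hence over its fraction field, which is separable over $\calK$. Over a field, the connected-\'etale sequence of a finite commutative group scheme splits if and only if the reduced subscheme is \'etale, and the splitting is then unique. This condition is insensitive to separable extensions. So the sequence splits $O_F$-linearly over $\calK$, and $\End_{O_F}(A_{j,\calK}[\frakp^\infty])$ contains a non-trivial idempotent. But $j\in J$, so this ring is contained in $F_\frakp$ by Theorem \ref{thm:tate}(2).
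\end{proof}

We can now prove Theorem \ref{thm:rigid}, in the following more precise form.

\begin{theorem}\label{thm:precise}
The subvariety $Z$ is special, of dimension $\kappa$. If $a\sim b$, then $\alpha_a=\alpha_b$. If $j\notin J$, then the $j$-th projection $Z\to Y$ is constant.
\end{theorem}
\begin{proof}
We first choose a suitable point. For $a\not\sim b$, the homomorphism $\log(\psi_a/\psi_b)$ is non-zero, so its kernel is a closed subgroup of $\pi_1(U)$ of infinite index. The complement of the union of these kernels is open, non-empty and stable under conjugation. By the Chebotarev density theorem, it contains the Frobenius element of a closed point $y$ of $U$. Let $x\in Z(k)$ lie over $y$, and let $Q$ be the order of the residue field of $y$.

We next bound $\dim Z$ from below. The space $\Lambda_x\otimes\bar\bbQ_p$ is a sum of lines indexed by all pairs $(j,\sigma)$. The $Q$-power Frobenius preserves $Z$ and fixes $x$. By the formula in the proof of Lemma \ref{lemma:local}, it acts on the line indexed by $a\in\Omega$ by
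\[\theta_a=Q\,\psi_a(\Frob_y)^{-2}.\]
By the choice of $y$, we have $\theta_a\neq\theta_b$ whenever $a\not\sim b$. This operator preserves each of the lattices $L_i$ of Proposition \ref{prop:linear}. If $\alpha_a=b_i$, then $L_i\otimes\bar\bbQ_p$ surjects onto the line indexed by $a$, by Lemma \ref{lemma:nonsplit}, and so $\theta_a$ is an eigenvalue on $L_i\otimes\bar\bbQ_p$. Let $\kappa_i$ be the number of classes which contain some $a$ with $\alpha_a=b_i$. We obtain
\[\dim Z=\sum_i\mathrm{rank}\,L_i\geq\sum_i\kappa_i\geq\kappa.\]

We now bound the dimension from above. A $\bbZ$-basis $f_1,\dots,f_m$ of $D$ defines a point of $H_m$ over the generic point of $Z$. Its closure $Z'$ is finite and surjective over $Z$. Choose $x'\in Z'(k)$ over $x$. Specialization gives a ring homomorphism $D\to\End(A_x)$ which extends the action of $O_F^n$. By Theorem \ref{thm:ST}, the completion of $H_m$ at $x'$ is a closed subgroup of $\calT_x$, whose reduced subscheme is the subtorus with rational cocharacter space
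\[L'=\{\mu\in\Lambda_x\otimes\bbQ_p: f^0\mu=\mu f^\et\text{ for all }f\in D\}.\]

If $j\notin J$, then $D$ contains an endomorphism $f$ of $A_j$ which specializes to an element of $K_{x_j}\setminus F$. Then $f^0-f^\et=(f-\bar f)^0$ is invertible in $F_p$, so the $j$-th component of every $\mu\in L'$ is zero. If $a\sim b$, take $f$ as in Lemma \ref{lemma:homs}. The maps $f^0$ and $f^\et$ are isomorphisms from the lines indexed by $a$ to the lines indexed by $b$. For $\mu\in L'\otimes\bar\bbQ_p$ we have $f^0\mu_a=\mu_bf^\et$, so $\mu_a$ determines $\mu_b$. It follows that $\dim L'\leq\kappa$, and
\[\dim Z=\dim Z'\leq\dim_{x'}H_m=\dim L'\leq\kappa.\]

All of these inequalities are therefore equalities. In particular $Z'$ is an irreducible component of $H_m$, so $Z$ is special. The equality $\sum_i\kappa_i=\kappa$ says that $\alpha_a$ is constant on each class. Finally, if $j\notin J$, the $j$-th projection is constant on the completion of $Z'$ at $x'$, which is reduced. Hence it is constant on $Z'$, and on $Z$.
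\end{proof}

\section{Applications to CM points}
\subsection{Invariant measures}
We say that a subvariety is \emph{$\alpha$-periodic} if it is irreducible, closed, and stable under $\Phi^{m\alpha}$ for some $m\geq1$. If no row of $\alpha$ is constant, such a subvariety is special by Theorem \ref{thm:rigid}. If a subset of $Y^n(k)$ is stable under $\Phi^\alpha$, then $\Phi^\alpha$ permutes the irreducible components of its closure, so these are $\alpha$-periodic.

For the quantitative statements we use a recurrence argument on Noetherian spaces which is well known in algebraic dynamics, compare \cite{Gig14}.

\begin{proposition}\label{prop:measure}
Let $\alpha\in\bbZ^{n\times I}$, let $V\subset Y^n$ be closed, and let $\epsilon>0$. There is a finite union $V'\subset V$ of $\alpha$-periodic subvarieties such that $\mu(V\setminus V')\leq\epsilon$ for every finitely supported $\Phi^\alpha$-invariant probability measure $\mu$ on $Y^n(k)$.
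\end{proposition}
\begin{proof}
We use Noetherian induction on $V$. Dividing $\epsilon$ by the number of components, we may assume that $V$ is irreducible. If $V$ is $\alpha$-periodic, take $V'=V$. Otherwise, choose $r\geq2/\epsilon$ and put
\[V_1=V\cap\bigcup_{0<i<r}\Phi^{i\alpha}(V).\]
This is a proper closed subset of $V$. The sets $\Phi^{i\alpha}(V\setminus V_1)$, for $0\leq i<r$, are pairwise disjoint and have the same measure. Hence $\mu(V\setminus V_1)\leq\epsilon/2$, and we apply the induction hypothesis to $V_1$ and $\epsilon/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Assume that $p$ splits completely in $F$, and let $z=(z_1,\dots,z_n)$ be admissible. Let $K_j=\End_{O_F}(A_{z_j})\otimes\bbQ$, which we identify with $K_{\red(z_j)}$. The Lie algebra of an abelian scheme over $\bar\bbZ_p$ is that of the connected part of its $p$-divisible group. So the CM type $\Theta_j$ of $A_{z_j}$ consists of the $d$ embeddings
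\[\tau_{j,\frakp}:K_j\to F_\frakp=\bbQ_p,\qquad t\mapsto t^0_\frakp.\]
Let $E\subset\bar\bbQ$ be generated by the images of all embeddings of all the $K_j$. It is a Galois CM field in which $p$ splits completely. The reflex norm $r_j:\mathrm{Res}_{E/\bbQ}\mathbb{G}_m\to\mathrm{Res}_{K_j/\bbQ}\mathbb{G}_m$ is given by
\[\tau(r_j(s))=\prod_{\gamma\in\Gal(E/\bbQ),\ \gamma^{-1}\tau\in\Theta_j}\gamma(s)\]
for every embedding $\tau:K_j\to E$.

We use the following case of the main theorem of complex multiplication \cite[Theorem 18.6]{Shi98}, with a suitable normalization of the Artin map. Let $s\in(E\otimes\bbA_f^p)^\times$ satisfy $s\bar s=1$, and let $\varsigma\in\Gal(\bar\bbQ/E)$ lift the Artin symbol of $s$. Then $\varsigma(z_j)=r_j(s)\cdot z_j$.

\begin{proposition}\label{prop:galois}
Let $O$ be the $\Gal(\bar\bbQ/E)$-orbit of $z$. There are $\varsigma\in\Gal(\bar\bbQ/E)$ and a matrix $\alpha$ with no constant row, and with entries of absolute value at most $3^n$, such that
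\[\red(\varsigma(z'))=\Phi^\alpha(\red(z'))\qquad\text{for all }z'\in O.\]
\end{proposition}
\begin{proof}
Let $v$ be the valuation of $E\subset\bbQ_p$. Since $p$ splits completely in $E$, the valuations $v\circ\gamma$, for $\gamma\in\Gal(E/\bbQ)$, are distinct. Given $\gamma$, choose $u\in E^\times$ with $v(\gamma u)=h$ and $v(\gamma'u)=0$ for $\gamma'\neq\gamma$, and put $s_\gamma=u/\bar u$. The formula for the reflex norm gives
\[v(\tau_{j,\frakp}(r_j(s_\gamma)))=h\,\alpha^\gamma_{j,\frakp},\qquad\alpha^\gamma_{j,\frakp}=\begin{cases}1&\text{if }\gamma^{-1}\tau_{j,\frakp}\in\Theta_j,\\-1&\text{otherwise.}\end{cases}\]

The $j$-th row of $\alpha^\gamma$ is constant if and only if $\gamma^{-1}\Theta_j$ is $\Theta_j$ or its complex conjugate. If this held for all $\gamma$, the reflex field of $\Theta_j$ would be imaginary quadratic, and $A_{z_j}$ would be isogenous to a power of an elliptic curve. So for each $j$ there is $\gamma_j$ such that the $j$-th row of $\alpha^{\gamma_j}$ is not constant. Put
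\[s=\prod_{i=1}^ns_{\gamma_i}^{3^{i-1}},\qquad\alpha=\sum_{i=1}^n3^{i-1}\alpha^{\gamma_i}.\]
A sum $\sum_i3^{i-1}\epsilon_i$ with $\epsilon_i\in\{0,\pm2\}$ vanishes only if every $\epsilon_i$ does. Hence no row of $\alpha$ is constant.

Let $\varsigma$ lift the Artin symbol of the image of $s$ in $(E\otimes\bbA_f^p)^\times$. Every $z'\in O$ has the same CM fields and CM types as $z$, so $\red(\varsigma(z'_j))=r_j(s)\cdot\red(z'_j)$ for all $j$. We conclude by Lemma \ref{lemma:points}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Delta$ be the finite set of matrices with no constant row and with entries of absolute value at most $3^n$. The $\Gal(\bar\bbQ/\bbQ)$-orbit of an admissible point is a disjoint union of orbits $O$ as in Proposition \ref{prop:galois}. Since $\varsigma$ permutes $O$, the image under $\red$ of the uniform measure on $O$ is invariant under $\Phi^\alpha$ for some $\alpha\in\Delta$.

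In particular, $\red(\Sigma)$ is a union of sets $\Sigma_\alpha$, for $\alpha\in\Delta$, where $\Sigma_\alpha$ is stable under $\Phi^\alpha$. The irreducible components of the closure of $\Sigma_\alpha$ are $\alpha$-periodic, hence special. This proves (1). For (2), let $V'$ be the union over $\alpha\in\Delta$ of the sets given by Proposition \ref{prop:measure}. In each $O$, the proportion of points which reduce into $V\setminus V'$ is at most $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:packets}}\label{subsec:packets}
Let $x\in Y^n(k)$, and let $O_F$ act diagonally on $A_x$. The center $E_x$ of $\End_{O_F}(A_x)\otimes\bbQ$ is a product of CM fields, one for each $O_F$-linear isogeny class among the $A_{x_j}$, and it maps onto each $K_{x_j}$. Let $\mathbf{T}_x$ be the torus over $\bbQ$ of elements $t$ of $E_x$ with $t\bar t=1$.

\begin{definition}
The \emph{packet} of $x$ is the set $P(x)=\{(t\cdot x_1,\dots,t\cdot x_n):t\in\mathbf{T}_x(\bbA_f^p)\}$.
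\end{definition}

The packets partition $Y^n(k)$, and they are finite because class numbers of tori are finite. Since $t$ commutes with every $O_F$-linear quasi-isogeny $A_{x_j}\to A_{x_{j'}}$, the function $\delta(x_j,x_{j'})$ is constant on each packet.

Let $\alpha$ be a matrix whose rows are all equal. Isogenies respect the connected parts of $p$-divisible groups, so we can choose the elements $t$ of Lemma \ref{lemma:points}, for $x_1,\dots,x_n$, to come from a single element of $\mathbf{T}_x(\bbQ)$. Thus $\Phi^\alpha$ preserves every packet.

\begin{proof}[Proof of Theorem \ref{thm:packets}]
Take $\alpha_{j,\frakp}=a_\frakp$, where the $a_\frakp$ are distinct integers. As $|I|\geq2$, no row of $\alpha$ is constant. A union of packets is stable under $\Phi^\alpha$, and (1) follows from Theorem \ref{thm:rigid}.

For (2), let $Z$ be an $\alpha$-periodic subvariety of dimension less than $nd$. We claim that $P(x^{(m)})\cap Z$ is empty for large $m$. We use the notation of \ref{subsub:classes}. By Theorem \ref{thm:precise} we have $\kappa<nd$, so there are two cases.

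In the first case some $j$ is not in $J$. Then the $j$-th coordinate is a constant $y$ on $Z$. If $P(x^{(m)})$ meets $Z$, then $x_j^{(m)}$ lies in the finite set $P(y)$, which fails for large $m$.

In the second case there are distinct pairs $(j,\sigma)\sim(j',\sigma')$. The corresponding entries of $\alpha$ are equal, so $\sigma$ and $\sigma'$ induce the same prime. As $p$ splits completely, we get $\sigma=\sigma'$ and $j\neq j'$. The element $f$ of Lemma \ref{lemma:homs} then commutes with $O_F$. So there is a non-zero $O_F$-linear homomorphism $A_{j,\bar\calK}\to A_{j',\bar\calK}$, and it is an isogeny because $j\in J$. By specialization, $\delta(y_j,y_{j'})$ is bounded for $y\in Z(k)$. Since $\delta(x^{(m)}_j,x^{(m)}_{j'})\to\infty$, the claim follows.

Now let $\epsilon>0$, and let $V'\subset V$ be given by Proposition \ref{prop:measure}. For large $m$ the packet $P(x^{(m)})$ does not meet $V'$, so the proportion of its points which lie in $V$ is at most $\epsilon$.
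\end{proof}

\subsection{Non-vanishing of toric periods}
For a packet $P=P(x)\subset Y(k)$, the group $C_P$ is the quotient of $\mathbf{T}_x(\bbA_f^p)$ by the stabilizer of $x$. As in \cite{BH16}, we obtain non-vanishing from density in a self-product.

\begin{proof}[Proof of Corollary \ref{cor:periods}]
Suppose that $P_m=P(x_m)$ are distinct packets with $\nu(f,P_m)<s$. Packets are stable under the $q$-power Frobenius, so those of bounded size consist of points over a fixed finite field. Hence $|P_m|\to\infty$.

For a given $B$, the number of $y\in Y(k)$ with $\delta(x,y)\leq B$ is bounded independently of $x$. Indeed, an ordinary abelian variety of dimension $d$ has a bounded number of subgroup schemes of order at most $B$, and an abelian variety with $O_F$-action carries a bounded number of pairs $(\lambda,\eta)$ up to isomorphism.

Choose $t_1,\dots,t_s,u_1,\dots,u_s\in C_{P_m}$ independently and uniformly at random. For $(i,j)\neq(i',j')$, the quotient $t_iu_j/(t_{i'}u_{j'})$ is uniformly distributed. So the probability that $\delta(t_iu_j\cdot x_m,t_{i'}u_{j'}\cdot x_m)\leq B$ tends to zero as $m\to\infty$. We can therefore make choices, depending on $m$, such that the sequence
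\[y^{(m)}=(t_iu_j\cdot x_m)_{i,j}\in Y^{s^2}(k)\]
satisfies the hypotheses of Theorem \ref{thm:packets}(2).

The translates of $f|_{P_m}$ by $t_1,\dots,t_s$ are linearly dependent. Hence $\det(f(t_iu_jt\cdot x_m))_{i,j}=0$ for all $t\in C_{P_m}$. In other words, $P(y^{(m)})$ is contained in the closed set
\[V=\{(y_{ij})\in Y^{s^2}:\det(f(y_{ij}))=0\}.\]
As $f$ is non-constant on every component of $Y$, the set $V$ is nowhere dense. This contradicts Theorem \ref{thm:packets}(2).
\end{proof}

\end{document}
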